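\documentclass[11pt,a4paper]{llncs}

\usepackage{fullpage}
\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\Order}{\mathrm{O}}
\newcommand{\OrderT}{\tilde{\mathrm{O}}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\Exp}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\NS}{\textnormal{\textsf{NS}}}
\newcommand{\LR}{\textnormal{\textsf{LReach}}}
\newcommand{\cost}{\mathrm{cost}}
\newcommand{\hits}{\mathrm{hits}}
\newcommand{\dist}{\mathrm{dist}}

\title{Near-Optimal Pass Lower Bounds for Shortest Paths and Augmenting Paths in Graph Streams}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}

\maketitle

\begin{abstract}
Breadth-first search decides whether two vertices of a graph stream are at distance at most $D$ in $\lceil D/2 \rceil$ passes and near-linear space. We prove that this is essentially optimal. For every $\eta>0$ there is a $c>0$ such that, for all $D \le n^c$, every randomized algorithm with less than $n^{1+c}$ bits of space needs more than $cD^{1-\eta}$ passes. The same bound holds for deciding whether a given bipartite matching has an augmenting path of length less than $2D$. It also follows that $(1+\epsilon)$-approximate shortest paths in undirected graphs need $\Omega(\epsilon^{-1+\eta})$ passes for all $\epsilon \ge n^{-c}$, which matches the exponent of $\epsilon$ in the best known algorithms.

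Guruswami and Onak [Algorithmica 2016] showed that breadth-first search is optimal for $D = \Order(\log n/\log\log n)$, against space $n^{1+\Order(1/D)}$. Our range of $D$ is exponentially larger, and the exponent in our space bound does not decay with $D$. Our instances are simple graphs and use no deletions, and the bounds already hold in two-party communication.
\end{abstract}

\section{Introduction}

A graph streaming algorithm reads the edges of an $n$-vertex graph in one or several passes and keeps only a small memory. In an {\em insertion-deletion} stream, edges may also be removed again \cite{agm12}. For \textsf{Maximum Matching} and \textsf{Minimum Vertex Cover}, the power of a single pass over such a stream is known. Strengthening a result of Assadi et al. \cite{akly16}, Dark and Konrad \cite{dk20} proved that an $\alpha$-approximation needs space $\Omega(n^2/\alpha^3)$ and $\Omega(n^2/\alpha^2)$, respectively, and both bounds are attained \cite{as22,ns22}. With {\em semi-streaming} space $\OrderT(n)$, a constant-factor approximate matching takes $\Theta(\log\log n)$ passes \cite{abkns25}.

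Far less is known about exact and nearly exact solutions. The basic step towards them is the search for an augmenting path, and the basic tool for this step is breadth-first search (BFS), which advances by one layer per pass. This raises one of the oldest questions in the area:
\begin{center}
 {\em Can a small-space algorithm explore $D$ layers of a graph in much fewer than $D$ passes?}
\end{center}
Feigenbaum et al. \cite{fkmsz08} gave a negative answer for computing a constant number of layers of a BFS tree. Guruswami and Onak \cite{go16} showed that deciding whether $\dist(s,t) \le 2(p+1)$ in $p$ passes requires space $n^{1+\Omega(1/p)}/p^{\Order(1)}$. Their bound is superlinear only for $p = \Order(\log n/\log\log n)$, and this is still the best published pass lower bound for semi-streaming reachability, exact distances and perfect matching. Chen et al. \cite{ckpssy21}, following Assadi and Raz \cite{ar20}, obtained space $n^{2-o(1)}$ for $o(\sqrt{\log n})$ passes, but on graphs whose depth is at least exponential in the number of passes. These results leave room for an algorithm with, say, $\sqrt{D}$ passes in space $n^{1.001}$. They do not decide either whether the factor $1/\epsilon$ in the pass complexity of $(1+\epsilon)$-approximate shortest paths \cite{ajjst22,ahs26} can be reduced at the price of logarithmic factors.

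\vspace{0.1cm}
\textbf{Our Results.}
We determine the exponent of $D$ and the exponent of $\epsilon$. For every $\eta>0$ there is a constant $c>0$ such that the following holds for all $D \le n^c$, all $\epsilon \ge n^{-c}$, and all randomized algorithms with less than $n^{1+c}$ bits of space.
\begin{enumerate}
 \item Deciding whether $\dist(s,t) \le D$ in an undirected unweighted graph takes more than $cD^{1-\eta}$ passes. So does $s$-$t$ reachability in a directed acyclic graph of depth $D$ (Corollary~\ref{cor:distance}).
 \item A $(1+\epsilon)$-approximation of $\dist(s,t)$ in an undirected unweighted graph takes more than $c\,\epsilon^{-1+\eta}$ passes (Corollary~\ref{cor:approx}).
 \item Deciding whether a given bipartite matching has an augmenting path of length less than $2D$ takes more than $cD^{1-\eta}$ passes (Theorem~\ref{thm:matching}).
\end{enumerate}
BFS solves the first and third problems in at most $D$ passes, even with deletions. Their semi-streaming pass complexity is therefore $D^{1-o(1)}$ whenever $\omega(1) \le D \le n^{o(1)}$. For the second problem, Assadi, Hoppenworth and Sundaresan \cite{ahs26} give an algorithm with $\Order(\epsilon^{-1}\log^2 n)$ passes and space $\OrderT(n/\epsilon)$. Hence, with space $n^{1+o(1)}$, the pass complexity is $\epsilon^{-1 \pm o(1)}$ for $n^{-o(1)} \le \epsilon \le (\log n)^{-\omega(1)}$.

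The constant $c$ does not depend on $D$, so our bounds say something new even for large constant $D$. At the other end of the range, they imply that exact bipartite \textsf{Maximum Matching} and \textsf{Minimum Vertex Cover} need $n^{\Omega(1)}$ passes.

Our constant $c = 2^{-\Order(1/\eta)}$ is very small, and we do not determine the pass complexity as a function of $n$ alone. Some restriction on $D$ is necessary, since shortest paths can be computed in $n^{1/3+o(1)}$ semi-streaming passes \cite{hlmt26}.

\vspace{0.1cm}
\textbf{The Two-party Model with Rounds.}
The lower bounds of \cite{dk20} come from a game in which Alice sends one message to Bob. We let them alternate. A {\em round} is one message, and the last message is the answer. Protocols may use public coins and err with probability at most $1/3$ on every input. If the edges of a graph are split between the two players, then a $p$-pass algorithm with $S$ bits of space gives a protocol with $2p$ rounds and at most $2pS$ bits. Restricting the rounds is essential, because bipartite matching, and thus reachability, has a protocol with $\OrderT(n)$ bits \cite{bbemn22}.

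\vspace{0.1cm}
\textbf{Our Techniques.}
As in \cite{dk20}, we isolate a problem about a table of which only a hidden part matters, and we then realize it as a graph. We call it \textsf{Nested Selection}. An instance consists of $T$ {\em selectors} and a $T$-by-$T$ {\em table}, and each selector and each table entry is a smaller instance. Exactly one selector is positive. The answer is the OR of the row that it indicates. An algorithm can either solve the selectors first and the row afterwards, in which case the rounds add up, or it can work on all rows in advance and pay a factor of $T$. It can also mix these strategies across rounds and recursion levels. We handle all mixtures at once by assigning a price to a query in each round and proving a linear inequality between the total price and the progress made. The lifting theorem of Chattopadhyay et al. \cite{cfkmp21} transfers this bound to communication.

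In the graph, a path traverses a selector, then an entry of the indicated row, and then a second copy of the same selector. The factor of $T$ is only useful if the $T$ rows share their vertices. The usual way of achieving this is to place them along the induced matchings or paths of a Ruzsa-Szemer\'{e}di type graph \cite{rs78}. For arbitrary gadgets this wastes a factor that grows with their depth, which we cannot afford on each of logarithmically many levels. Instead, we draw all gadgets in one lattice with coordinates for time, position and height. Each row is sheared to travel at its own velocity. Seen from one row, the edges of all other rows gain height steeply. We maintain the invariant that a negative gadget stays disconnected {\em even if every steep edge of the lattice is added}. The waste per level is then a small power of $T$, regardless of the depth.

It remains to make the number of rounds nearly equal to the depth. The two copies of a selector contribute twice to the depth but only once to the rounds. We therefore use an unbalanced recursion with $r=da$ levels, in which no branch descends into a selector more than $a$ times. The depth and the number of rounds are then both $\binom{r}{a} \ge d^a$ up to a factor of $2^{\Order(a)}$ and a factor depending only on $d$. Choosing a large constant $d$ gives the exponent $1-\eta$.

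Several ingredients have precedents. Selecting an induced matching from both ends through recursively hidden vertex sets is the approach of \cite{ar20,ckpssy21}. Replacing the edges of such a graph by smaller hard instances is the hierarchical embedding of \cite{kn24,akns24}. Lattice graphs whose edge directions are in convex position go back to Behrend's construction \cite{b46} and were used by Hesse \cite{h03} for shortcut lower bounds. Our shears are the Galilean symmetries of the paraboloid, and nesting them resembles parabolic rescaling in harmonic analysis (e.g. \cite{bd15}). Subinstances that address a table also appear in the cheat sheet functions of \cite{abk16}.

\vspace{0.1cm}
\textbf{Further Related Work.}
Polynomial pass lower bounds are known for the lexicographically first maximal independent set and for minimum $s$-$t$ cut with exponentially large weights \cite{ack19}, and for $k$-cores \cite{aglmm24}. Every constant-factor approximation of undirected distances needs $\Omega(\log n/\log\log n)$ semi-streaming passes \cite{ahs26}. For finding matchings in insertion-only streams, greedy is optimal in one pass \cite{ajx26}, and a $(1-\epsilon)$-approximation needs $\Omega(\log(1/\epsilon))$ passes for constant $\epsilon$ \cite{as23,lnns26}. An exact bipartite matching can be found in $n^{2/3+o(1)}$ passes \cite{hlmt26}.

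\vspace{0.1cm}
\textbf{Outline.}
Section~\ref{sec:ns} contains the lower bound for \textsf{Nested Selection}. Section~\ref{sec:paths} embeds this problem into a layered graph and derives the results on distances. Section~\ref{sec:matching} treats matchings and vertex covers and recalls the upper bounds. All logarithms are binary.

\section{Nested Selection} \label{sec:ns}

We first define a promise problem on bit strings. Fix an index set $I$ of size $T \ge 2$.

\begin{problem}[\textsf{Nested Selection}]
For integers $a,r \ge 0$, the inputs of $\NS_{a,r}$ are defined recursively.
\begin{enumerate}
 \item If $r=0$, an input is one bit. It is {\em positive} if the bit is $1$ and {\em negative} otherwise.
 \item If $r \ge 1$ and $a=0$, an input is a list $(Z_j)_{j \in I}$ of inputs of $\NS_{0,r-1}$. It is positive if some $Z_j$ is positive, and negative if all $Z_j$ are negative.
 \item If $r,a \ge 1$, an input consists of {\em selectors} $(Y_i)_{i \in I}$, which are inputs of $\NS_{a-1,r-1}$, and {\em entries} $(Z_{i,j})_{i,j \in I}$, which are inputs of $\NS_{a,r-1}$. Suppose that one selector $Y_{i^*}$ is positive and all others are negative. Then the input is positive if some $Z_{i^*,j}$ is positive, and negative if all $Z_{i^*,j}$ are negative.
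\end{enumerate}
All other inputs violate the promise. The task is to tell positive from negative inputs.
\end{problem}

Let $m$ be the number of bits in an input. By induction, $m \le (T+T^2)^r \le T^{3r}$, and $m \ge T^{2r}$ if $a \ge 1$.

In the two-party version $\NS^b_{a,r}$, each of the $m$ bits is split between the players. Alice holds a string $\alpha \in \{0,1\}^b$, Bob holds a string $\beta \in \{0,1\}^b$, and the bit is
\[
 g(\alpha,\beta) = 1 + \langle \alpha,\beta \rangle \bmod 2 \ .
\]

An {\em $R$-round query algorithm} reads a set of input bits in each of $R$ rounds. The set may depend on its random coins and on the answers from earlier rounds. The function $g$ has discrepancy at most $2^{-b/2}$. For such functions, Theorem~5.1 of \cite{cfkmp21} turns a protocol into a query algorithm with the same number of rounds that samples the transcript up to statistical distance $2^{-\Omega(b)}$. We use the following special case.

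\begin{theorem}[\cite{cfkmp21}] \label{thm:lifting}
There is an integer $c_0 \ge 1$ with the following property. Let $f$ be a promise problem on $m \ge 2$ bits and let $b \ge c_0 \log m$. If $f \circ g^m$ has a protocol with $R$ rounds and $C \le 2bm$ bits, then $f$ has an $R$-round query algorithm that errs with probability at most $2/5$ and makes at most $c_0(C/b+1)$ queries.
\end{theorem}

We now define a distribution $\mu_{a,r}$ on negative inputs, together with a set of $T^r$ {\em critical} bits for each input in its support.
\begin{enumerate}
 \item If $r=0$, the input is the bit $0$, and this bit is critical.
 \item If $r \ge 1$ and $a=0$, the $Z_j$ are drawn independently from $\mu_{0,r-1}$. The critical bits are those of all $Z_j$.
 \item If $r,a \ge 1$, first draw all selectors from $\mu_{a-1,r-1}$ and all entries from $\mu_{a,r-1}$, independently, and call the resulting string $X^0$. Pick a uniform $i^* \in I$ and a uniform critical bit $e$ of $Y_{i^*}$. The input $X$ is $X^0$ with $e$ flipped. Its critical bits are those of the entries $Z_{i^*,j}$, for $j \in I$.
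\end{enumerate}
By induction, every input in the support is negative, and flipping any one of its critical bits makes it positive.

The number of rounds that the problem withstands is governed by
\[
 \kappa(a,r) = \sum_{i=0}^{a} \binom{r}{i} 2^{-i} \ .
\]
We have $\kappa(0,r)=\kappa(a,0)=1$ and, for $a,r \ge 1$,
\begin{equation} \label{eq:kappa}
 \kappa(a,r) = \kappa(a,r-1) + \tfrac12\, \kappa(a-1,r-1) \ .
\end{equation}
The next lemma charges a price of $T^{-\sigma_t}$ for a query in round $t$. Low prices give a strong bound, and $\kappa$ limits how many rounds can have low prices.

\begin{lemma} \label{lem:prices}
Let $\sigma_1,\dots,\sigma_R$ be real numbers with $\sum_t 2^{\sigma_t} < \kappa(a,r)$. Run an $R$-round query algorithm on $X \sim \mu_{a,r}$. Let $q_t$ be the number of queries in round $t$, let $\cost = \sum_t T^{-\sigma_t} q_t$, and let $\hits$ be the number of critical bits of $X$ that are queried. Then
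\[
 \Exp[\hits] \le 7^r \cdot \Exp[\cost] \ .
\]
\end{lemma}
\begin{proof}
We use induction on $r$. There is nothing to prove for $R=0$. If $r=0$ or $a=0$, then $\kappa(a,r)=1$, so all $\sigma_t$ are negative and $\hits \le \cost$. Assume that $a,r,R \ge 1$, and put $K=7^{r-1}$ and $\Lambda = T^r/(2K)$.

\smallskip
{\em Capping the cost.} Modify the algorithm so that, on every string, it stops just before the first round that would raise its cost above $\Lambda$. If this changes a run, then the original run had $\hits \le T^r = 2K\Lambda \le 2K \cdot \cost$. The modification thus loses at most $2K \cdot \cost$ hits, and it does not increase the cost. It therefore suffices to prove $\Exp[\hits] \le 5K \cdot \Exp[\cost]$ for algorithms whose cost is at most $\Lambda$ on every string. We assume this from now on.

\smallskip
{\em Splitting the rounds.} Let $t^* \le R$ be the largest index with
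\begin{equation} \label{eq:early}
 \sum_{t<t^*} 2^{\sigma_t} < \kappa(a-1,r-1) \ .
\end{equation}
Put $\sigma'_t = \sigma_t - 1$ for $t \le t^*$, and $\sigma'_t=\sigma_t$ for $t>t^*$. We claim that
\begin{equation} \label{eq:late}
 \sum_t 2^{\sigma'_t} < \kappa(a,r-1) \ .
\end{equation}
If $t^*<R$, then $\sum_{t \le t^*} 2^{\sigma_t} \ge \kappa(a-1,r-1)$. Passing to $\sigma'$ halves this part of the sum, and (\ref{eq:late}) follows from (\ref{eq:kappa}). If $t^*=R$, then the left side of (\ref{eq:late}) is less than $\kappa(a,r)/2$. This is at most $\kappa(a,r-1)$ by (\ref{eq:kappa}), because $\kappa(a-1,r-1) \le \kappa(a,r-1)$.

\smallskip
{\em The selectors.} Run the algorithm with the same coins on $X$ and on $X^0$. The two runs make the same queries up to and including the first round in which $e$ is queried. Let $\mathcal{E}$ be the event that $e$ is queried before round $t^*$. Let $W$ be the expected cost of rounds $1,\dots,t^*$ of the run on $X^0$. The symbols $\cost$ and $\hits$ continue to refer to the run on $X$.

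For a fixed $i$, the first $t^*-1$ rounds on $X^0$ form a query algorithm for $Y_i \sim \mu_{a-1,r-1}$ that samples the rest of $X^0$ by itself. By (\ref{eq:early}), the induction hypothesis applies to it. Summing over $i$, these rounds query in expectation at most $KW$ of the $T^r$ critical bits of the selectors. Given $X^0$ and the coins, $e$ is uniform among these bits. Hence
\begin{equation} \label{eq:event}
 \Pr[\mathcal{E}] \le KW/T^r \ .
\end{equation}
Outside $\mathcal{E}$, the two runs make the same queries in rounds $1,\dots,t^*$. Therefore $W \le \Exp[\cost] + \Lambda \cdot \Pr[\mathcal{E}] \le \Exp[\cost] + W/2$, that is,
\begin{equation} \label{eq:W}
 W \le 2 \cdot \Exp[\cost] \ .
\end{equation}

\smallskip
{\em The selected row.} Define the {\em truncated run} as the run on $X$, except that in the event $\mathcal{E}$ it stops right after the round in which $e$ is first queried. For a fixed $j$, the entry $Z_{i^*,j}$ has distribution $\mu_{a,r-1}$ and is independent of $i^*$, $e$ and the remaining parts of $X^0$. The truncated run is thus a query algorithm for this entry that samples everything else by itself. By (\ref{eq:late}), the induction hypothesis applies to it with the exponents $\sigma'_t$. Let $q'_t$ be the number of queries that the truncated run makes to row $i^*$ in round $t$. Summing over $j$ gives
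\[
 \Exp[\hits \cdot \mathbf{1}_{\neg\mathcal{E}}] \ \le\ K \cdot \Exp\Big[\, T \sum_{t \le t^*} T^{-\sigma_t} q'_t + \sum_{t>t^*} T^{-\sigma_t} q'_t \,\Big] \ .
\]
Every query of the truncated run in a round $t \le t^*$ is also made in round $t$ of the run on $X^0$. That run is independent of the uniform index $i^*$. So the first sum has expectation at most $W/T$. The second sum is at most $\cost$. Together with (\ref{eq:event}) and (\ref{eq:W}), we get
\[
 \Exp[\hits] \ \le\ T^r \cdot \Pr[\mathcal{E}] + K\big(W + \Exp[\cost]\big) \ \le\ 2KW + K \cdot \Exp[\cost] \ \le\ 5K \cdot \Exp[\cost] \ .
\]
\qed
\end{proof}

\begin{theorem} \label{thm:ns}
Let $a,r \ge 1$, $0 \le \sigma \le r$, and $b \ge c_0 \log m$. Every protocol for $\NS^b_{a,r}$ with fewer than $\kappa(a,r)/2^{\sigma}$ rounds communicates at least $T^{r+\sigma}/(10\,c_0 \cdot 7^r)$ bits.
\end{theorem}
\begin{proof}
Let the protocol use $C \ge 1$ bits. If $C>2bm$, we are done because $m \ge T^{2r}$. Otherwise Theorem~\ref{thm:lifting} yields a query algorithm with the same number of rounds, error at most $2/5$, and $Q \le 2c_0C$ queries.

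Draw $X \sim \mu_{a,r}$, and let $X'$ be $X$ with a uniform critical bit flipped. Since $X$ is negative and $X'$ is positive, the run on $X$ must query the flipped bit with probability at least $1/5$. By Lemma~\ref{lem:prices} with $\sigma_t=\sigma$ for all $t$, this probability is
\[
 \Exp[\hits]/T^r \le 7^r Q/T^{r+\sigma} \ .
\]
Thus $Q \ge T^{r+\sigma}/(5 \cdot 7^r)$, and the bound on $C$ follows.
\qed
\end{proof}

\section{Shortest Paths} \label{sec:paths}

In this section we reduce \textsf{Nested Selection} to the following problem.

\begin{problem}[\textsf{Layered Reachability}]
In $\LR^{n,D}$, a set of $n$ vertices is publicly partitioned into layers $U_0,\dots,U_D$, with $s \in U_0$ and $t \in U_D$. For each $i$, one publicly designated player holds a set of edges directed from $U_{i-1}$ to $U_i$. The players must decide whether there is a directed path from $s$ to $t$.
\end{problem}

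\subsection{Reduction}

Let $d \ge 1$ and $k \ge 2$ be integers, let $I=\{0,\dots,k-1\}^d$, so that $T=k^d$, and let $w$ be a divisor of $b$. Put
\[
 L_r = 7^r \cdot \frac{2b}{w} \qquad \text{and} \qquad V_r = (15kd)^r \cdot 2^{w+1} \ .
\]
Vertices are points $(\tau,x,h) \in \Z \times \Z^d \times \Z$. We call $\tau$ the {\em time}, $x$ the {\em position} and $h$ the {\em height}. Norms are Euclidean. For $v \in \Z^d$, the {\em shear} with velocity $v$ is the linear map
\[
 B_v(\tau,x,h) = \big(\tau,\ x+\tau v,\ h + 2\langle v,x \rangle + \tau\|v\|^2\big) \ .
\]
Expanding gives $B_v B_{v'} = B_{v+v'}$. In particular, $B_v$ is a bijection of the lattice with inverse $B_{-v}$.

For every input $X$ of $\NS^b_{a,r}$, whether or not it satisfies the promise, we define a directed graph $G(X)$ with {\em source} $(0,0,0)$ and {\em sink} $(L_r,0,0)$.

\vspace{0.1cm}
\textbf{A Single Bit ($r=0$).}
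Cut the strings $\alpha$ and $\beta$ into blocks $\alpha_i$ and $\beta_i$ of $w$ bits, for $1 \le i \le b/w$. We identify $w$-bit strings with the integers $0,\dots,2^w-1$. All vertices have height $0$ and a position on the first coordinate axis, so we write them as pairs (time, position). For each $i$ and each $q \in \{0,1\}$:
\begin{itemize}
 \item Alice adds the edge from $(2i-2,\,q)$ to $(2i-1,\,2\alpha_i+q)$, except when $i=q=1$.
 \item For each $y \in \{0,1\}^w$, Bob adds the edge from $(2i-1,\,2y+q)$ to $(2i,\,q+\langle y,\beta_i\rangle \bmod 2)$.
\end{itemize}
The unique maximal path from the source ends at time $L_0$ in position $\langle\alpha,\beta\rangle \bmod 2$. It therefore reaches the sink if and only if $g(\alpha,\beta)=1$.

For the two recursive cases, write $L=L_{r-1}$ and $V=V_{r-1}$, and define offsets and velocities
\[
 o_j = 4VL \cdot j \qquad \text{and} \qquad v_i = 11V \cdot i \qquad (i,j \in I) \ .
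\]

\vspace{0.1cm}
\textbf{A List ($r \ge 1$, $a=0$).}
Take the translated copies $G(Z_j)+(3L,o_j,0)$, for $j \in I$. Add an edge from the source to the source of each copy, and from the sink of each copy to the sink.

\vspace{0.1cm}
\textbf{Selectors and a Table ($r,a \ge 1$).}
For all $i,j \in I$, take the following copies.
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l@{\qquad}l@{\qquad}l}
 \hline
 Copy & Placement & Times \\
 \hline
 front selector $i$ & $G(Y_i)+(L,o_i,0)$ & $[L,2L]$ \\
 entry $(i,j)$ & $B_{v_i}\big(G(Z_{i,j})+(0,o_j,0)\big)+(3L,0,0)$ & $[3L,4L]$ \\
 back selector $i$ & $G(Y_i)+(5L,o_i,0)$ & $[5L,6L]$ \\
 \hline
\end{tabular}
\end{center}
For all $i,j \in I$, add an edge
\begin{enumerate}
 \item from the source to the source of front selector $i$,
 \item from the sink of front selector $i$ to the source of entry $(i,j)$,
 \item from the sink of entry $(i,j)$ to the source of back selector $i$, and
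 \item from the sink of back selector $i$ to the sink.
\end{enumerate}

In both cases, $G(X)$ is the union of these edge sets. Entries from different rows may share vertices. We call the newly added edges {\em connectors} and give them to Alice. The time intervals that connectors span are the {\em gaps}. Each gap has length at least $L$.

\subsection{Analysis}

We call a vector $(\tau,x,h)$ with $\tau \ge 1$
\begin{align*}
 V\text{-{\em slow}} \quad &\text{if} \quad \|x\| \le V\tau \ \text{ and } \ |h| \le V^2\tau \ , \\
 V\text{-{\em steep}} \quad &\text{if} \quad h \ge 7V(\|x\|+V\tau) \ .
\end{align*}
An edge is slow or steep if its head minus its tail is. A sum of $V$-slow vectors is $V$-slow.

\begin{lemma} \label{lem:shear}
Let $\Delta$ be a vector, let $v \in \Z^d$, and let $V' \ge V+\|v\|$.
\begin{enumerate}
 \item[(i)] If $\Delta$ is $V$-slow, then $B_v\Delta$ is $V'$-slow.
 \item[(ii)] If $\Delta$ is $V$-slow and $\|v\| \ge 11V$, then $B_v\Delta$ is $V$-steep.
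 \item[(iii)] If $\Delta$ is $V'$-steep, then $B_v\Delta$ is $V$-steep.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\Delta=(\tau,x,h)$ and $B_v\Delta=(\tau,x',h')$, and note that $\|x'\| \le \|x\|+\tau\|v\|$.

(i) We have $\|x'\| \le (V+\|v\|)\tau$ and $|h'| \le (V^2+2V\|v\|+\|v\|^2)\tau$.

(ii) Let $\omega=\|v\|/V$. Then $h' \ge (\omega^2-2\omega-1)V^2\tau$, whereas $7V(\|x'\|+V\tau) \le 7(\omega+2)V^2\tau$. The difference of the coefficients is $\omega^2-9\omega-15$, which is positive for $\omega \ge 11$.

(iii) We have
\[
 h' \ \ge\ (7V'-2\|v\|)\|x\| + 7V'^2\tau \ \ge\ 7V\|x\| + 7V(\|v\|+V)\tau \ \ge\ 7V(\|x'\|+V\tau) \ .
\]
\qed
\end{proof}

The next lemma bounds the size and the depth of the construction.

\begin{lemma} \label{lem:structure}
For every input $X$ of $\NS^b_{a,r}$, the following holds.
\begin{enumerate}
 \item[(i)] Every edge of $G(X)$ is $V_r$-slow. Every endpoint of an edge, other than the source, is a $V_r$-slow vector with time at most $L_r$.
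 \item[(ii)] There are times $0=\tau_0<\dots<\tau_\ell=L_r$ such that every edge leads from some $\tau_{i-1}$ to $\tau_i$. The edges of each such step are determined by the input of a single player. The times and the players do not depend on $X$.
 \item[(iii)] The number $\ell=\ell(a,r)$ of steps satisfies
 \[
  \ell(a,r)+2 \le (L_0+2r+2) \sum_{i=0}^{a}\binom{r}{i}2^i \ .
 \]
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $r$. For $r=0$, all claims are immediate from the definition.

(i) Let $P=11V(k-1)\sqrt{d}$ and $M=4V(k-1)\sqrt{d}$. Then $\|v_i\| \le P$, both $\|o_j\|$ and $\|o_j-o_i\|$ are at most $ML$, and
\begin{equation} \label{eq:speed}
 V+P+M \le 15kdV = V_r \ .
\end{equation}
The edges inside the copies are $V_r$-slow by Lemma~\ref{lem:shear}(i). The source and the sink of entry $(i,j)$ are
\[
 \big(3L,\ o_j,\ 2\langle v_i,o_j\rangle\big) \qquad \text{and} \qquad \big(4L,\ o_j+Lv_i,\ 2\langle v_i,o_j\rangle+L\|v_i\|^2\big) \ .
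\]
So every connector lasts at least $L$ time units, changes the position by at most $(P+M)L$, and changes the height by at most $(2PM+P^2)L$. By (\ref{eq:speed}), it is $V_r$-slow.

Within a copy, each endpoint other than the source of the copy, and also the sink of the copy, differs from that source by a $V_r$-slow vector. This follows from the induction hypothesis and Lemma~\ref{lem:shear}(i). Every endpoint in $G(X)$ other than the source is a sum of such differences and of connectors, and is thus $V_r$-slow.

(ii) Shears preserve time. Copies that occupy the same time interval encode inputs of the same problem, so they have the same steps, owned by the same players. Each gap adds one step, owned by Alice.

(iii) We have $\ell(a,0)=L_0$ and $\ell(0,r)=L_0+2r$. For $a,r \ge 1$, we have $\ell(a,r)=\ell(a,r-1)+2\ell(a-1,r-1)+4$, that is,
\[
 \ell(a,r)+2 = \big(\ell(a,r-1)+2\big) + 2\big(\ell(a-1,r-1)+2\big) \ .
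\]
By Pascal's rule, the sum in the statement satisfies the same recurrence.
\qed
\end{proof}

For an input $X$ of $\NS^b_{a,r}$, let $G^+(X)$ be $G(X)$ together with {\em all} $V_r$-steep edges between lattice points. We first show that steep edges do not let a path switch between copies that lie side by side.

\begin{lemma} \label{lem:array}
Let $(X_j)_{j \in I}$ be inputs of $\NS^b_{a',r-1}$, for some $a' \ge 0$, and let $L=L_{r-1}$ and $V=V_{r-1}$. Consider the union of the copies $G(X_j)+(0,o_j,0)$ and all $V$-steep edges. If it contains a path from the source of copy $j$ to the sink of copy $j'$, then $j=j'$ and $G^+(X_j)$ contains a path from its source to its sink.
\end{lemma}
\begin{proof}
The path lasts $L$ time units and has total height change $0$. Its edges from the copies are $V$-slow. In total they lose at most $V^2L$ in height and move the position by a distance of at most $VL$. Its steep edges therefore gain at most $V^2L$ in height, and so they move the position by a distance of at most $VL/7$. Hence all positions on the path are within distance $2VL$ of $o_j$.

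By Lemma~\ref{lem:structure}(i), the positions in any other copy are within distance $VL$ of the offset of that copy, and thus at distance at least $3VL$ from $o_j$. So $j'=j$, and the path uses only edges of copy $j$ and steep edges. The set of steep edges is invariant under translation, which completes the proof.
\qed
\end{proof}

We can now prove the invariant on which the construction rests.

\begin{lemma} \label{lem:correct}
If $X$ is positive, then $G(X)$ contains a path from the source to the sink. If $X$ is negative, then $G^+(X)$ contains no such path.
\end{lemma}
\begin{proof}
We use induction on $r$. For $r=0$, the graph $G(X)$ contains such a path if and only if $X$ is positive. Its edges keep the height and steep edges increase it, so no path from the source to the sink uses a steep edge.

Let $r \ge 1$. If $X$ is positive, concatenate connectors with the paths through a positive list element, or with the paths through front selector $i^*$, a positive entry $(i^*,j)$ and back selector $i^*$.

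Now let $X$ be negative, and suppose that $\pi$ is a path from the source to the sink in $G^+(X)$. We claim that $\pi$ uses a connector in every gap. The only edges of $G(X)$ that overlap the interior of a gap are its connectors. If $\pi$ used none of them, then its $V_r$-steep edges would last at least $L$ time units, and its other edges at most $6L$. Its height would change by at least $7V_r^2L-6V_r^2L>0$, although the source and the sink both have height $0$. This proves the claim.

The connectors cut $\pi$ into segments, each leading from the source of a copy to the sink of a copy. By Lemma~\ref{lem:shear}(iii) with $v=0$, every $V_r$-steep edge is $V$-steep. If $a=0$, Lemma~\ref{lem:array} thus gives a source-sink path in some $G^+(Z_j)$. This contradicts the induction hypothesis, since all $Z_j$ are negative.

Let $a \ge 1$. Apply Lemma~\ref{lem:array} to the segment in the time interval $[L,2L]$. It starts and ends in the same front selector, and by the induction hypothesis this selector is not negative. Hence it is selector $i^*$. The same argument shows that the segment in $[5L,6L]$ starts at the source of back selector $i^*$. By the definition of the connectors, the segment in $[3L,4L]$ therefore leads from the source of an entry $(i^*,j)$ to the sink of an entry $(i^*,j')$.

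Translate this middle segment by $(-3L,0,0)$ and apply $B_{-v_{i^*}}$. Its edges are transformed as follows.
\begin{itemize}
 \item An edge of an entry $(i^*,j'')$ becomes an edge of $G(Z_{i^*,j''})+(0,o_{j''},0)$.
 \item An edge of an entry in a row $i \ne i^*$ becomes an edge whose head minus tail is $B_{v_i-v_{i^*}}\Delta$ for a $V$-slow vector $\Delta$. Since $\|v_i-v_{i^*}\| \ge 11V$, it is $V$-steep by Lemma~\ref{lem:shear}(ii).
 \item A $V_r$-steep edge becomes $V$-steep by Lemma~\ref{lem:shear}(iii) and (\ref{eq:speed}).
\end{itemize}
Lemma~\ref{lem:array} now yields a source-sink path in $G^+(Z_{i^*,j})$. As $Z_{i^*,j}$ is negative, this contradicts the induction hypothesis.
\qed
\end{proof}

It remains to choose the parameters.

\begin{theorem} \label{thm:main}
For every $\eta \in (0,1)$ there is a $c=2^{-\Order(1/\eta)}$ such that the following holds for all integers $n$ and $D$ with $1 \le D \le n^c$. Every protocol for $\LR^{n,D}$ with at most $cD^{1-\eta}$ rounds communicates at least $n^{1+2c}$ bits.
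\end{theorem}
\begin{proof}
Let $d=2^{\lceil 12/\eta \rceil}$. Then $d^\eta \ge 2^{12} \ge 12 \cdot 256$, and so
\begin{equation} \label{eq:d}
 d/256 \ge (12d)^{1-\eta} \ .
\end{equation}
Let $u_0$ be the least integer with $u_0 \ge (d+2)^2$ and $2^{u_0} \ge 36c_0d^2(105d)^d$, and let
\[
 c = \min\left\{ \frac{1}{96c_0d^3},\ \frac{1}{(d+2)^2u_0} \right\} \ .
\]
Then $c=d^{-\Order(1)}$ and $c \le 1/d$. If $D<96c_0d^3$, then $cD^{1-\eta}<1$ and no such protocol exists. Otherwise, let $a \ge 1$ be the largest integer with $8c_0d^2(12d)^a \le D$, and put
\[
 r=da, \qquad u=\left\lfloor \frac{\log n}{(d+2)^2a} \right\rfloor, \qquad k=2^u, \qquad w=ua, \qquad b=3c_0d^2w \ .
\]
Since $a \le \log D \le c\log n$, we have $u \ge u_0$. As $u_0 \ge (d+2)^2$, the definition of $u$ gives
\begin{equation} \label{eq:n}
 k^{(d+2)^2a} \le n \le k^{((d+2)^2+1)a} \ .
\end{equation}
Moreover, $\log m \le 3r\log T=3d^2w$, so $b \ge c_0\log m$. Finally, $L_0=6c_0d^2$ and $V_0=2k^a$.

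\smallskip
{\em The graph has at most $D$ steps.} Since $\sum_{i \le a}\binom{da}{i} \le (3d)^a$, Lemma~\ref{lem:structure}(iii) gives
\[
 \ell(a,r) \le (6c_0d^2+2da+2)(6d)^a \le 8c_0d^2a\,(6d)^a \le 8c_0d^2(12d)^a \le D \ .
\]

{\em The graph has at most $n$ vertices.} We have
\[
 3V_rL_r = 36c_0d^2(105d)^{da}\,k^{(d+1)a} \le k^{(d+2)a} \ .
\]
By Lemma~\ref{lem:structure}(i) and (\ref{eq:n}), all endpoints lie in a fixed box whose number of lattice points is at most
\[
 (L_r+1)(2V_rL_r+1)^d(2V_r^2L_r+1) \le \tfrac23\,(3V_rL_r)^{d+2} \le \tfrac23\, n \ .
\]
Let layer $U_i$ consist of the points of this box at time $\tau_i$, and let $s$ be the source. Attach a path with $D-\ell(a,r)$ new vertices to the sink, give its edges to Alice, and let $t$ be its last vertex (the sink itself if $\ell(a,r)=D$). Since $D \le n/3$, we can pad the graph with isolated vertices to exactly $n$ vertices. By Lemma~\ref{lem:structure}(ii), the players can build this instance of $\LR^{n,D}$ without communication. By Lemma~\ref{lem:correct}, its answer is the answer of $\NS^b_{a,r}$.

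\smallskip
{\em The lower bound.} We apply Theorem~\ref{thm:ns} with $\sigma=7a \le r$. We have $\kappa(a,r) \ge \binom{da}{a}2^{-a} \ge (d/2)^a$. By the maximality of $a$, we also have $(12d)^a > D/(96c_0d^3) \ge cD$. With (\ref{eq:d}), this gives
\[
 \kappa(a,r)/2^\sigma \ \ge\ (d/256)^a \ \ge\ (12d)^{(1-\eta)a} \ >\ cD^{1-\eta} \ .
\]
The theorem thus applies to our protocol. Since $10c_0 \cdot 7^{r} \le k^a$, the protocol communicates at least
\[
 T^{r+\sigma}/k^a = k^{(d^2+7d-1)a}
\]
bits. For $d \ge 15$ we have $d^2+7d-1 \ge (1+2/d)\big((d+2)^2+1\big)$. By (\ref{eq:n}), the number of bits is therefore at least $n^{1+2/d} \ge n^{1+2c}$.
\qed
\end{proof}

The following streaming bounds hold for algorithms that err with probability at most $1/3$, on insertion-only streams of simple graphs.

\begin{corollary} \label{cor:distance}
For every $\eta \in (0,1)$ there is a $c>0$ such that, for all $1 \le D \le n^c$, every streaming algorithm with at most $cD^{1-\eta}$ passes needs at least $n^{1+c}$ bits of space for each of the following tasks:
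\begin{enumerate}
 \item deciding $s$-$t$ reachability in a directed acyclic graph whose paths have at most $D$ edges;
 \item distinguishing $\dist(s,t)=D$ from $\dist(s,t) \ge D+2$ in an undirected unweighted graph.
\end{enumerate}
\end{corollary}
\begin{proof}
The first task contains $\LR^{n,D}$. For the second, ignore the directions of the edges. An $s$-$t$ path of length $D$ must advance by one layer in each step, so it is a directed path. Every other $s$-$t$ path has length at least $D+2$, by parity.

Let $c'$ be the constant of Theorem~\ref{thm:main} and let $c=c'/2$. An algorithm with $p \le cD^{1-\eta}$ passes and space $S$ gives a protocol with $2p \le c'D^{1-\eta} \le n^{c'}$ rounds and at most $2pS$ bits. Hence $S \ge n^{1+2c'}/n^{c'} \ge n^{1+c}$.
\qed
\end{proof}

\begin{corollary} \label{cor:approx}
For every $\eta \in (0,1)$ there is a $c>0$ such that, for all $n^{-c} \le \epsilon \le 1$, every streaming algorithm that computes a $(1+\epsilon)$-approximation of $\dist(s,t)$ in undirected unweighted graphs in at most $c\,\epsilon^{-1+\eta}$ passes needs at least $n^{1+c}$ bits of space.
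\end{corollary}
\begin{proof}
Let $D=\lfloor 1/\epsilon \rfloor \ge 1/(2\epsilon)$. As $(1+\epsilon)D<D+2$, the algorithm solves the second task of Corollary~\ref{cor:distance}. The claim follows with half the constant of that corollary.
\qed
\end{proof}

\section{Maximum Matching and Minimum Vertex Cover} \label{sec:matching}

We now transfer Theorem~\ref{thm:main} to matchings, using the standard vertex-splitting reduction (e.g. \cite{go16,ar20}).

\subsection{Reduction}

Given an instance of $\LR^{n,D}$, define a bipartite graph $H$ as follows. It has a left vertex $y^+$ for every vertex $y \ne t$, and a right vertex $y^-$ for every vertex $y \ne s$. It contains the matching
\[
 M_0=\{\, y^+y^- \ : \ y \ne s,t \,\} \ ,
\]
which is known to both players. For every directed edge $(y,z)$, it contains the edge $y^+z^-$, which is held by the owner of $(y,z)$.

\subsection{Analysis}

\begin{theorem} \label{thm:matching}
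For every $\eta \in (0,1)$ there is a $c>0$ such that the following holds for all $1 \le D \le n^c$. Consider bipartite graphs with at most $n$ vertices on each side, together with a matching that is known in advance. Every streaming algorithm that decides in at most $cD^{1-\eta}$ passes whether this matching has an augmenting path of length less than $2D$ needs at least $n^{1+c}$ bits of space. This holds even under the promise that the matching is maximum if there is no such path.
\end{theorem}
\begin{proof}
The only vertices of $H$ that $M_0$ leaves unmatched are $s^+$ and $t^-$. An augmenting path therefore has the form $s^+, y_1^-, y_1^+, y_2^-, y_2^+, \dots, t^-$, and it corresponds to the directed path $s,y_1,y_2,\dots,t$. Conversely, every directed $s$-$t$ path has $D$ edges and yields an augmenting path of length $2D-1$. If there is no augmenting path, then $M_0$ is maximum. An algorithm for the stated task thus solves $\LR^{n,D}$, and the bound follows as in Corollary~\ref{cor:distance}.
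\qed
\end{proof}

By K\H{o}nig's theorem, a maximum matching and a minimum vertex cover of $H$ have the same size. This size is $n-1$ if $t$ is reachable from $s$, and $n-2$ otherwise. Taking $\eta=1/2$ and $D=\lfloor n^c \rfloor$ gives the following.

\begin{corollary}
There is a $c>0$ such that, with space $\Order(n^{1+c})$, computing the exact size of a maximum matching or of a minimum vertex cover in a bipartite graph requires $\Omega(n^c)$ passes. Two-party protocols with $\Order(n^{1+c})$ bits for these problems require $\Omega(n^c)$ rounds.
\end{corollary}

\subsection{Breadth-first Search in Insertion-deletion Streams}

For completeness, we recall the folklore algorithm which shows that the exponent of $D$ in our bounds cannot be improved, even if the stream contains deletions.

\begin{enumerate}
 \item Start with $S_0=\{s\}$.
 \item \textbf{In pass $i$:} For each vertex $y$, count the insertions minus the deletions of edges from $S_{i-1}$ to $y$.
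 \item \textbf{After pass $i$:} Let $S_i$ consist of $S_{i-1}$ and all vertices with a nonzero counter.
\end{enumerate}

\noindent \textbf{Analysis:} The final graph is simple, so it suffices to keep the counters modulo $n+1$, which takes $\Order(n\log n)$ bits. By induction, $S_i$ is the set of vertices at distance at most $i$ from $s$. In the same passes we can run a search from $t$ along reversed edges. Then $\dist(s,t) \le D$ if and only if the forward set after $\lceil D/2 \rceil$ passes meets the backward set after $\lfloor D/2 \rfloor$ passes.

For augmenting paths in a bipartite graph, store the matching and start from all unmatched left vertices. Each pass follows one non-matching edge from left to right, and the matching edges are followed in memory. After $D$ passes, the search has reached an unmatched right vertex if and only if there is an augmenting path of length less than $2D$.

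Together with Corollary~\ref{cor:distance} and Theorem~\ref{thm:matching}, applied with every fixed $\eta>0$, this gives our final statement.

\begin{theorem}
Let $\omega(1) \le D \le n^{o(1)}$. With $\OrderT(n)$ space, the optimal number of passes for deciding whether $\dist(s,t) \le D$, and for deciding whether a given bipartite matching has an augmenting path of length less than $2D$, is $D^{1-o(1)}$. This holds for deterministic and for randomized algorithms, in insertion-only and in insertion-deletion streams.
\end{theorem}

\begin{thebibliography}{99}

\bibitem{abk16}
S.~Aaronson, S.~Ben-David, and R.~Kothari.
Separations in query complexity using cheat sheets. STOC 2016.

\bibitem{agm12}
K.~J. Ahn, S.~Guha, and A.~McGregor.
Analyzing graph structure via linear measurements. SODA 2012.

\bibitem{abkns25}
S.~Assadi, S.~Behnezhad, C.~Konrad, K.~K. Naidu, and J.~Sundaresan.
Settling the pass complexity of approximate matchings in dynamic graph streams. SODA 2025.

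\bibitem{ack19}
S.~Assadi, Y.~Chen, and S.~Khanna.
Polynomial pass lower bounds for graph streaming algorithms. STOC 2019.

\bibitem{aglmm24}
S.~Assadi, P.~Ghosh, B.~Loff, P.~Mittal, and S.~Mukhopadhyay.
Polynomial pass semi-streaming lower bounds for $k$-cores and degeneracy. CCC 2024.

\bibitem{ahs26}
S.~Assadi, G.~Hoppenworth, and J.~Sundaresan.
Better bounds for semi-streaming single-source shortest paths. SODA 2026.

\bibitem{ajjst22}
S.~Assadi, A.~Jambulapati, Y.~Jin, A.~Sidford, and K.~Tian.
Semi-streaming bipartite matching in fewer passes and optimal space. SODA 2022.

\bibitem{ajx26}
S.~Assadi, M.~Jiang, and M.~Xiang.
Semi-streaming matching in a single pass II: Greedy is optimal. arXiv:2607.14656, 2026.

\bibitem{akly16}
S.~Assadi, S.~Khanna, Y.~Li, and G.~Yaroslavtsev.
Maximum matchings in dynamic graph streams and the simultaneous communication model. SODA 2016.

\bibitem{akns24}
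S.~Assadi, C.~Konrad, K.~K. Naidu, and J.~Sundaresan.
$\Order(\log\log n)$ passes is optimal for semi-streaming maximal independent set. STOC 2024.

\bibitem{ar20}
S.~Assadi and R.~Raz.
Near-quadratic lower bounds for two-pass graph streaming algorithms. FOCS 2020.

\bibitem{as22}
S.~Assadi and V.~Shah.
An asymptotically optimal algorithm for maximum matching in dynamic streams. ITCS 2022.

\bibitem{as23}
S.~Assadi and J.~Sundaresan.
Hidden permutations to the rescue: Multi-pass streaming lower bounds for approximate matchings. FOCS 2023.

\bibitem{b46}
F.~A. Behrend.
On sets of integers which contain no three terms in arithmetical progression. Proc. Natl. Acad. Sci. USA 32(12), 1946.

\bibitem{bbemn22}
J.~Blikstad, J.~van den Brand, Y.~Efron, S.~Mukhopadhyay, and D.~Nanongkai.
Nearly optimal communication and query complexity of bipartite matching. FOCS 2022.

\bibitem{bd15}
J.~Bourgain and C.~Demeter.
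The proof of the $\ell^2$ decoupling conjecture. Ann. of Math. 182(1), 2015.

\bibitem{cfkmp21}
A.~Chattopadhyay, Y.~Filmus, S.~Koroth, O.~Meir, and T.~Pitassi.
Query-to-communication lifting using low-discrepancy gadgets. SIAM J. Comput. 50(1), 2021. Theorem numbers refer to arXiv:1904.13056.

\bibitem{ckpssy21}
L.~Chen, G.~Kol, D.~Paramonov, R.~R. Saxena, Z.~Song, and H.~Yu.
Almost optimal super-constant-pass streaming lower bounds for reachability. STOC 2021.

\bibitem{dk20}
J.~Dark and C.~Konrad.
Optimal lower bounds for matching and vertex cover in dynamic graph streams. CCC 2020.

\bibitem{fkmsz08}
J.~Feigenbaum, S.~Kannan, A.~McGregor, S.~Suri, and J.~Zhang.
Graph distances in the data-stream model. SIAM J. Comput. 38(5), 2008.

\bibitem{go16}
V.~Guruswami and K.~Onak.
Superlinear lower bounds for multipass graph processing. Algorithmica 76(3), 2016.

\bibitem{h03}
W.~Hesse.
Directed graphs requiring large numbers of shortcuts. SODA 2003.

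\bibitem{hlmt26}
G.~Hoppenworth, G.~Z. Li, S.~Mahabadi, and J.~Tarnawski.
Semi-streaming reachability and shortest paths in $n^{1/3+o(1)}$ passes. arXiv:2611.05061, 2026.

\bibitem{kn24}
C.~Konrad and K.~K. Naidu.
An unconditional lower bound for two-pass streaming algorithms for maximum matching approximation. SODA 2024.

\bibitem{lnns26}
Y.~P. Liu, K.~Naidu, H.-A. Nguyen, and J.~Sundaresan.
An unconditional space-approximation lower bound for semi-streaming matching. arXiv:2610.36577, 2026.

\bibitem{ns22}
K.~K. Naidu and V.~Shah.
Space optimal vertex cover in dynamic streams. APPROX 2022.

\bibitem{rs78}
I.~Z. Ruzsa and E.~Szemer\'{e}di.
Triple systems with no six points carrying three triangles. Colloq. Math. Soc. J\'{a}nos Bolyai 18, 1978.

\end{thebibliography}

\end{document}
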